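\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Janson}{Janson's inequality}
\newtheorem*{Bourgain}{Bourgain's theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{cl}{Claim}
\makeatletter
\@addtoreset{cl}{section}
\makeatother

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Sharp thresholds for the theorems of Schur and Rado]{Sharp thresholds for the random Schur and Rado theorems}
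\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Rado's theorem has a sharp threshold in random subsets of $\{1,\dots,n\}$, for every partition regular linear equation in at least three variables and every number of colours. We also prove that Schur's theorem has a sharp threshold in every sequence of finite Abelian groups. Such results were previously known only for Schur triples and arithmetic progressions in cyclic groups. The proof combines Bourgain's theorem on coarse thresholds with a container argument, and requires no symmetry of the ground set.
\end{abstract}

\maketitle

\section{Introduction}

Many of the classical theorems of Ramsey theory and additive combinatorics remain true inside very sparse random sets. Thanks to the work of R\"odl and Ruci\'nski~\cite{RR95,RR97}, Conlon and Gowers~\cite{CG} and Schacht~\cite{Sch}, and to the method of hypergraph containers~\cite{BMS2,ST}, the density at which this happens is now known up to a constant factor for a wide class of problems. Much less is known about what happens within that constant factor.

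Write $V_p$ for the random subset of a finite set $V$ that contains each element independently with probability $p$. A property has a \emph{sharp threshold} at $\hat p$ if, for every fixed $\eps>0$, the probability that $V_p$ has the property tends to $0$ when $p\le(1-\eps)\hat p$ and to $1$ when $p\ge(1+\eps)\hat p$. Balogh, Morris and Samotij~\cite{BMS} found the sharp threshold above which the largest sum-free subset of $(\ZZ_{2n})_p$ consists of its odd elements, and Bushaw, Collares Neto, Morris and Smith~\cite{BCMS} extended this to all Abelian groups of even order. In those results the extremal set is known in advance, and the threshold is decided by whether a single element can be added to it.

Here we study the corresponding partition problem, in which the structure at the threshold is not known. Let $k\ge3$, let $a_1,\dots,a_k$ be non-zero integers, and consider the equation
\begin{equation}\label{eq:main}
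a_1x_1+\dots+a_kx_k=0.
\end{equation}
As is usual in this area, only solutions with distinct entries are counted. A set of integers is \emph{$r$-Rado} if each of its $r$-colourings contains a monochromatic solution. Rado~\cite{Rado} proved that the positive integers are $r$-Rado for every $r$ if and only if some non-empty subset of the coefficients sums to zero; such equations are called \emph{partition regular}. The case $x+y=z$ is Schur's theorem, and in that case we use the term \emph{$r$-Schur}, also for subsets of Abelian groups.

Let $[n]=\{1,\dots,n\}$. In 1996, Graham, R\"odl and Ruci\'nski~\cite{GRR} showed that the threshold for $[n]_p$ to be $2$-Schur has order $n^{-1/2}$. By the results of R\"odl and Ruci\'nski~\cite{RR97} and Friedgut, R\"odl and Schacht~\cite{FRS}, the threshold has order $n^{-(k-2)/(k-1)}$ for every partition regular equation and every $r\ge2$.

Sharpness has proved much harder. Friedgut, R\"odl, Ruci\'nski and Tetali~\cite{FRRT} established it for monochromatic triangles in $2$-colourings of random graphs. Friedgut, H\`an, Person and Schacht~\cite{FHPS} did so for van der Waerden's theorem in $\ZZ_n$, and Schulenburg~\cite{Schu} for Schur's theorem in $\ZZ_n$, again with two colours. The strongest results are due to Friedgut, Kuperwasser, Samotij and Schacht~\cite{FKSS}, who allow any number of colours for arithmetic progressions in $\ZZ_n$, and for Schur triples in $\ZZ_n$ with $n$ prime. As they point out, their method needs a transitive group of symmetries, and so does not apply to $[n]$.

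Our main theorem settles the question in the integers, for all equations at once.

\begin{thm}\label{thm:rado}
Let $k\ge3$ and $r\ge2$, and suppose that~\eqref{eq:main} is partition regular. There is a function $c(n)$, bounded above and below by positive constants, such that for every $\eps>0$,
\[
\PP\big([n]_p\text{ is $r$-Rado}\big)\to
\begin{cases}
0&\text{if }p\le(1-\eps)\,c(n)\,n^{-(k-2)/(k-1)},\\
1&\text{if }p\ge(1+\eps)\,c(n)\,n^{-(k-2)/(k-1)}
\end{cases}
\]
as $n\to\infty$.
\end{thm}

Besides Schur's equation, this covers $x_1+\dots+x_{k-1}=x_k$ for every $k$, and the Sidon equation $x+y=z+w$. For Schur triples we can also treat every Abelian group.

\begin{thm}\label{thm:groups}
Let $r\ge2$. There are constants $c_0,c_1>0$, and a number $c(G)\in[c_0,c_1]$ for each finite Abelian group $G$, such that for every $\eps>0$,
\[
\PP\big(G_p\text{ is $r$-Schur}\big)\to
\begin{cases}
0&\text{if }p\le(1-\eps)\,c(G)\,|G|^{-1/2},\\
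1&\text{if }p\ge(1+\eps)\,c(G)\,|G|^{-1/2}
\end{cases}
\]
as $|G|\to\infty$.
\end{thm}

The outline of the proof follows~\cite{FHPS,FKSS}. If the threshold is not sharp, then adding a certain bounded set $B$ destroys all proper colourings more effectively than adding many random elements does. One contradicts this by using containers to deal with all colourings simultaneously. There are two obstacles to carrying this out in our setting.

The first is that $B$ cannot be moved around by symmetries, and may consist of highly atypical elements. We keep $B$ fixed, and resample the solutions that pass through it instead.

The second is present even in cyclic groups. The general theorem of~\cite{FKSS} assumes, roughly speaking, that whenever many elements are forced to take one colour, the forced elements contain many solutions. This is false for most of the equations we consider. For example, take $x+y+z=w$ and two colours. If the class $1 \pmod 4$ is red, then the class $3\pmod 4$ is forced to be blue, and conversely, yet neither class contains a solution. We do not try to rule out such rigid colourings. Instead, we show that if $B$ is incompatible with one of them, then so is a tree of solutions, and that this tree can be perturbed in so many ways that random elements will find a copy.

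We do not prove that $c(n)$ converges; for the analogous question about random graphs, see~\cite{Conlon,FKSS}. Systems of several equations are also left open.

Section~\ref{sec:prelim} collects our tools. In Section~\ref{sec:frozen} we sort the proper colourings of a random set into few classes, and in Section~\ref{sec:criterion} we use this to reduce both theorems to a deterministic statement. That statement is proved for $k=3$ in Section~\ref{sec:three}, and for $k\ge4$ in Section~\ref{sec:four}.

\section{Preliminaries and tools}\label{sec:prelim}

\subsection{The hypergraph of solutions}

Let $V$ be $[n]$ or an Abelian group of order $n$; in the latter case the equation is $x+y=z$ and $k=3$. Let $\cH$ be the $k$-uniform hypergraph on $V$ whose edges are the sets that, in some order, form a solution. For $1\le j\le k-1$,
\begin{equation}\label{eq:deg}
\text{every set of $j$ vertices lies in $O(n^{k-1-j})$ edges.}
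\end{equation}
Colourings take values in $[r]$, and a colouring of $Z\subseteq V$ is \emph{proper} if no edge inside $Z$ is monochromatic. Let $\cR$ be the family of sets with no proper colouring.

The following theorem is proved in~\cite{RR97,FRS} for $[n]$, and in~\cite[Theorem~1.6 and Section~2.5]{FKSS} for Abelian groups. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

\begin{thm}\label{thm:weak}
There are constants $c_0,c_1>0$ such that, with high probability, $V_p$ has a proper $2$-colouring if $p\le c_0n^{-(k-2)/(k-1)}$, and $V_p\in\cR$ if $p\ge c_1n^{-(k-2)/(k-1)}$.
\end{thm}

Call $p$ \emph{critical} if $p=\Theta(n^{-(k-2)/(k-1)})$, and write $N=pn$. For critical $p$ we have $N\to\infty$, $p=O(1/N)$ and $p^{k-1}n^{k-2}=\Theta(1)$. By~\eqref{eq:deg}, the expected number of edges inside $V_p$ is $O(N)$, and
\begin{equation}\label{eq:lambda}
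\lambda(S):=\sum_{e\in\cH,\ e\supseteq S}p^{|e\setminus S|}=O\big(N^{1-|S|}\big)\qquad\text{whenever }1\le|S|\le k-1.
\end{equation}

A \emph{link} of a vertex $x$ is a set $e\setminus\{x\}$ with $x\in e\in\cH$. Given $X,Z\subseteq V$, let $\cS_Z(X)$ be the set of links of vertices of $X$ that are contained in $Z$, and let $A_Z(X)$ be their union.

\begin{lemma}\label{lem:local}
Let $p$ be critical, let $Z=V_p$, and let $X\subseteq V$ be a fixed set of bounded size. Then $\Ex|\cS_Z(X)|=O(1)$, and the following hold with probability $1-O(1/N)$:
\begin{itemize}
\item[$(a)$] $X\cap Z=\emptyset$, and no edge inside $X\cup Z$ has between $2$ and $k-1$ vertices in $X$;
\item[$(b)$] the members of $\cS_Z(X)$ are pairwise disjoint;
\item[$(c)$] no edge inside $Z$ has two vertices in $A_Z(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound on the expectation and part $(a)$ are immediate from~\eqref{eq:lambda}. Now fix a link $S$ and condition on $S\subseteq Z$. If $S'\ne S$ is a link of $x'\in X$ that meets $S$, then $(S\cap S')\cup\{x'\}$ has between $2$ and $k-1$ elements. By~\eqref{eq:lambda}, the expected number of such $S'\subseteq Z$ is $O(1/N)$. Summing over $S$ gives $(b)$.

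The same calculation shows that, with probability $1-O(1/N)$, no edge inside $Z$ has two vertices in a single member of $\cS_Z(X)$. It remains to exclude an edge $e\subseteq Z$ that meets two disjoint members of $\cS_Z(X)$ in one vertex each. The expected number of edges is $O(N)$, and each of the two links contributes a factor $O(1/N)$, by~\eqref{eq:lambda} applied to pairs. This proves $(c)$.
\end{proof}

\subsection{Probabilistic tools}

We use Janson's inequality in the following form (see~\cite[Chapter~2]{JLR}).

\begin{Janson}
Let $(B_i)_{i\in I}$ be subsets of $V$. Put $\mu=\sum_ip^{|B_i|}$ and $\Delta=\sum p^{|B_i\cup B_j|}$, where the second sum is over ordered pairs $(i,j)$, possibly equal, with $B_i\cap B_j\ne\emptyset$. The probability that $V_p$ contains none of the $B_i$ is at most $e^{-\mu^2/(2\Delta)}$.
\end{Janson}

A \emph{tree} is a $k$-uniform hypergraph built from a single vertex by repeatedly adding an edge that contains exactly one old vertex. A \emph{homomorphism} from a tree $T$ to $\cH$ is a map on vertices that sends each edge onto an edge, and a \emph{copy} of $T$ is an injective homomorphism. If $T$ has $t$ edges, then a family of copies of $T$ is \emph{$\theta$-dense} if it has at least $\theta n^{1+(k-2)t}$ members.

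\begin{lemma}\label{lem:trees}
Let $p$ be critical, let $\eps,\theta\in(0,1)$, and let $T$ be a tree. There is $c>0$ such that, for every $\theta$-dense family of copies of $T$, the set $V_{\eps p}$ contains a member of the family with probability at least $1-e^{-cN}$.
\end{lemma}

\begin{proof}
Since $T$ has $1+(k-1)t$ vertices, the expected number of members in $V_{\eps p}$ is $\mu=\Omega(N)$. Fix one member, with vertex set $W$. Any copy meeting $W$ can be built by starting at a vertex of $W$ and adding edges one at a time. Each edge meets the union of $W$ and the earlier edges in one of $O(1)$ non-empty sets. By~\eqref{eq:lambda}, the expected number of such copies, given $W\subseteq V_{\eps p}$, is $O(1)$. Thus $\Delta=O(\mu)$, and Janson's inequality applies.
\end{proof}

The next result is from Bourgain's appendix to~\cite{Fri}; see~\cite[Section~10.5]{OD} for the form used here.\footnote{It is stated there for indicator functions of variance at least $0.01$. The general case follows by applying it to the union or the intersection of boundedly many independent copies of the event. The statement in~\cite{OD} also allows restrictions that decrease the probability, but these do not exist for increasing events when $p$ is small.}

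\begin{Bourgain}
For all $K,\alpha>0$ there exist $\delta,L>0$ with the following property. Let $\cR$ be an increasing family of subsets of a finite set $V$, and put $\mu(t)=\PP(V_t\in\cR)$. Suppose that $p\le\delta$, that $\alpha\le\mu(p)\le1-\alpha$, and that $p\mu'(p)\le K$. Then, with probability at least $\delta$, the set $V_p$ has a subset in the family
\[
\big\{B\subseteq V\colon |B|\le L\text{ and }\PP(V_p\cup B\in\cR)\ge\mu(p)+\delta\big\}.
\]
\end{Bourgain}

\subsection{A container lemma}

The following lemma is a variant of the hard-core container lemma of Campos and Samotij~\cite{CS}, and the idea of its proof is theirs.

\begin{lemma}\label{lem:containers}
Let $\cI$ be a non-empty decreasing family of subsets of a finite set $Y$, and let $q,\delta\in(0,1/2)$. There is a family $\cF$ of at most $\sum_{i\le2q|Y|/\delta}\binom{|Y|}{i}$ subsets of $Y$ such that:
\begin{itemize}
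\item[$(a)$] every member of $\cI$ is contained in a member of $\cF$;
\item[$(b)$] for each $F\in\cF$, one can couple $Y_q$ with a random set $W\in\cI$ so that
\[
\Ex\big|(F\cap Y_q)\setminus W\big|\le\delta q|Y|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $T\subseteq Y$, let $z(T)=\PP(T\cup Y_q\in\cI)$. If $T\in\cI$, then $z(T)\ge(1-q)^{|Y|}\ge e^{-2q|Y|}$. Given $I\in\cI$, choose $T\subseteq I$ maximal subject to $z(T)\le(1-\delta)^{|T|}$. Then $|T|\le2q|Y|/\delta$, and by maximality $I$ is contained in
\[
F(T)=\big\{y\in Y\colon z(T\cup\{y\})>(1-\delta)z(T)\big\}.
\]
Let $\cF$ consist of the sets $F(T)$ that arise in this way.

For $(b)$, let $W$ have the law of $Y_q$ conditioned on the decreasing event $T\cup Y_q\in\cI$. By Harris's inequality, $W$ is stochastically dominated by $Y_q$, so they can be coupled with $W\subseteq Y_q$. For $y\in F(T)$ we have $\PP(y\in W)=q\,z(T\cup\{y\})/z(T)\ge(1-\delta)q$, and hence $\PP(y\in Y_q\setminus W)\le\delta q$.
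\end{proof}

\subsection{Notation}

Implied constants may depend on the equation, on $r$, on the constants in the definition of a critical $p$, and on parameters that have been fixed. They never depend on $n$, on the group, or on the choice of subsets of $V$. We assume throughout that $n$ is large.

\section{Frozen colourings}\label{sec:frozen}

Given a partial colouring $\psi$ of $V$, define the \emph{list} of a vertex $x$ by
\[
L_\psi(x)=\big\{j\in[r]\colon\text{no link of $x$ is entirely coloured $j$ by $\psi$}\big\}.
\]
Every proper colouring that extends $\psi$ and colours $x$ gives it a colour from $L_\psi(x)$. Thus $j\in L_\psi(x)$ says that $x$ is `safe' for colour $j$, in the language of~\cite{BMS}.

We shall show that the proper colourings of $V_p$ can be divided into few classes, each with a common `frozen' part. On a typical bounded set of vertices, the frozen part imposes no constraint beyond what some proper colouring can avoid, and accounts for every constraint that cannot be avoided.

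\begin{prop}\label{prop:frozen}
Let $p$ be critical and fix $m,\eta>0$. Let $X$ be a random subset of $V$ with $|X|\le m$ and $\PP(x\in X)\le m/n$ for every $x\in V$. With probability at least $1-\eta$, the set $Z=V_p$ has a family $\Psi$ of at most $e^{\eta N}$ partial colourings such that:
\begin{itemize}
\item[$(a)$] every proper colouring of $Z$ extends a member of $\Psi$;
\item[$(b)$] for each $\psi\in\Psi$, with probability at least $1-\eta$ over the choice of $X$, there is a proper colouring $\varphi$ of $Z$ with $L_\varphi(x)\supseteq L_\psi(x)$ for all $x\in X$.
\end{itemize}
\end{prop}

\begin{proof}
Call $X$ \emph{tidy} if the members of $\cS_Z(X)$ are pairwise disjoint and $|A_Z(X)|\le M$. By Lemma~\ref{lem:local} and Markov's inequality, we can fix $M$ so that, with probability at least $1-\eta/2$ over $Z$,
\begin{equation}\label{eq:tidy}
\PP_X(X\text{ is not tidy})\le\eta/2.
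\end{equation}
Let $X'$ be an independent copy of $X$. For $j\in\{1,2\}$, let $\pi_j=\pi_j(Z)$ be the probability that $X$ and $X'$ are both tidy and $|A_Z(X)\cap A_Z(X')|\ge j$.

\begin{cl}
$\Ex[\pi_1]=O(N^{-1})$ and $\Ex[\pi_2]=O(N^{-2})$.
\end{cl}

\begin{proof}
Fix a set $S$ of at most $2k$ vertices, and condition on $S\subseteq Z$. Let $T\subseteq S$ with $1\le|T|\le k-1$. The expected number of members of $\cS_Z(X')$ whose intersection with $S$ is $T$ is at most
\begin{equation}\label{eq:hit}
\frac mn\cdot\frac{k\lambda(T)}{p}=O\big(N^{-|T|}\big).
\end{equation}
Taking $S$ to be a member of $\cS_Z(X)$ and summing gives the bound on $\Ex[\pi_1]$.

Two common vertices of $A_Z(X)$ and $A_Z(X')$ lie in a set $S$ that is either a member of $\cS_Z(X)$ or the union of two disjoint members. The expected number of such sets $S$ is $O(1)$. Given $S\subseteq Z$, the probability that one member of $\cS_Z(X')$ has two vertices in $S$ is $O(N^{-2})$, by~\eqref{eq:hit}. Otherwise two disjoint members meet $S$ in one vertex each. The first contributes a factor $O(1/N)$, by~\eqref{eq:hit}. For each value of $X'$, the second contributes at most $\sum\lambda(\{x,z\})=O(1/N)$, where the sum is over distinct $x\in X'$ and $z\in S$.
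\end{proof}

Hence there is a constant $C$ such that, with probability at least $1-\eta$, the set $Z$ satisfies~\eqref{eq:tidy} and
\[
|Z|\le2N,\qquad\pi_1\le C/N,\qquad\pi_2\le N^{-3/2}.
\]
Fix such a set $Z$. We may assume that it has a proper colouring, since otherwise we can take $\Psi=\emptyset$.

Identify each partial colouring of $Z$ with its graph, a subset of $Y=Z\times[r]$. Let $\cI$ be the family of partial colourings that extend to proper colourings of $Z$. Apply Lemma~\ref{lem:containers} with $\delta$ so small that $4rC\delta\le\eta^2/4$, and with $q$ a constant so small that $|\cF|\le e^{\eta N}$. Discard the members of $\cF$ that contain no proper colouring of $Z$.

Each remaining $F$ offers at least one colour to every $z\in Z$. Let $\psi_F$ give $z$ the colour $j$ if this is the only colour offered, and leave $z$ uncoloured otherwise. The family $\Psi$ of these $\psi_F$ satisfies $(a)$.

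Fix $F$ and write $\psi=\psi_F$. Let $X$ be tidy. The members of $\cS_Z(X)$ are disjoint and have at least two elements each. So there is a colouring $\chi_X\subseteq F$ of $A_Z(X)$ under which a member of $\cS_Z(X)$ is monochromatic only if $\psi$ already colours all of it with one colour. If $\chi_X\in\cI$, then any proper colouring $\varphi\supseteq\chi_X$ of $Z$ has the property required in $(b)$. Call $X$ \emph{bad} if it is tidy and $\chi_X\notin\cI$. By~\eqref{eq:tidy}, it suffices to show that $\PP(X\text{ is bad})\le\eta/2$.

Let $(Y_q,W)$ be the coupling for $F$ from Lemma~\ref{lem:containers}, and put $D=(F\cap Y_q)\setminus W$. For $y\in Y$, define
\[
d(y)=\Ex_X\Big[\mathbf 1\big\{X\text{ is bad and }y\in\chi_X\subseteq Y_q\big\}\,q^{-|\chi_X|}\Big].
\]
If $X$ is bad and $\chi_X\subseteq Y_q$, then $\chi_X$ meets $D$, because $W\in\cI$. Therefore
\[
\PP(X\text{ is bad})\le\Ex\sum_{y\in D}d(y)\le\big(\Ex|D|\big)^{1/2}\Big(\Ex\sum_{y\in Y}d(y)^2\Big)^{1/2}.
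\]
Expanding the square gives
\[
\Ex\sum_{y\in Y}d(y)^2=\Ex_{X,X'}\Big[\mathbf 1\{X,X'\text{ are bad}\}\,|\chi_X\cap\chi_{X'}|\,q^{-|\chi_X\cap\chi_{X'}|}\Big]\le\frac{\pi_1}{q}+\frac{M\pi_2}{q^M}\le\frac{2C}{qN}.
\]
Since $\Ex|D|\le2r\delta qN$, it follows that $\PP(X\text{ is bad})^2\le4rC\delta\le\eta^2/4$.
\end{proof}

\section{A criterion for a sharp threshold}\label{sec:criterion}

In this section we reduce both theorems to a statement about dense subsets of $V$.

\begin{defn}
Let $X_1,\dots,X_r\subseteq V$. A copy of a tree is an \emph{obstruction} if it has no proper colouring in which, for every $j$, each of its vertices in $X_j$ receives colour $j$. For $\beta>0$ and $b\in V$, let
\[
K_\beta(b)=\big\{j\in[r]\colon\text{fewer than $\beta n^{k-2}$ links of $b$ are contained in $X_j$}\big\}.
\]
\end{defn}

One should think of $X_j$ as the set of vertices forced to take colour $j$, and of $K_\beta(b)$ as the set of colours that $b$ is unlikely to lose to a random link.

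\begin{prop}\label{prop:criterion}
Suppose that for each $n$ there is a family $\cB$ of subsets of $V$ with the following two properties.
\begin{itemize}
\item[$(i)$] For every fixed $L$ and critical $p$, with high probability every subset of $V_p$ of size at most $L$ belongs to $\cB$.
\item[$(ii)$] For all $L,\beta>0$ there exist $\theta,t>0$ such that the following holds for large $n$ and all $X_1,\dots,X_r\subseteq V$. If some $B\in\cB$ with $|B|\le L$ has no proper colouring from the lists $K_\beta$, then there is a $\theta$-dense family of copies of a tree with at most $t$ edges, all of which are obstructions.
\end{itemize}
Then $\cR$ has a sharp threshold, of order $n^{-(k-2)/(k-1)}$.
\end{prop}

\begin{proof}
Let $\mu(s)=\PP(V_s\in\cR)$, and define $\hat p$ by $\mu(\hat p)=1/2$. By Theorem~\ref{thm:weak}, $\hat p$ is critical. Suppose that the threshold is not sharp. Then there are $\alpha,\eps_0>0$ and, along a subsequence, critical values $p_0$ such that $\alpha\le\mu\le1-\alpha$ on the interval $[p_0,(1+\eps_0)p_0]$.

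Put $K=2/\log(1+\eps_0)$, and let $p$ maximize $\mu(s)-K\log s$ on this interval. Then $K\log(p/p_0)\le1$, so $p\le(1+\eps_0)^{1/2}p_0$. By maximality,
\begin{equation}\label{eq:slow}
\mu\big((1+\eps)p\big)-\mu(p)\le K\eps\qquad\text{for all }0<\eps\le(1+\eps_0)^{1/2}-1.
\end{equation}
In particular, $p\mu'(p)\le K$. Let $Z=V_p$. By Bourgain's theorem and $(i)$, there are constants $\delta,L>0$ and a set $B\in\cB$ with $|B|\le L$ such that
\begin{equation}\label{eq:booster}
\PP\big(Z\notin\cR\text{ and }Z\cup B\in\cR\big)\ge\delta.
\end{equation}
We shall deduce that adding $V_{\eps p}$ to $Z$ has a comparable effect, however small $\eps$ is. This will contradict~\eqref{eq:slow}.

The first step is to separate the links of $B$ from the rest of $Z$. Fix $M$ so that, with probability at least $1-\delta/2$, the conclusions of Lemma~\ref{lem:local} hold for $X=B$ and $|\cS_Z(B)|\le M$. Consider all collections $\cS$ of at most $M$ links of vertices of $B$ that are disjoint from each other and from $B$. Give $\cS$ the weight $p^{|Q|}$, where $Q=Q(\cS)$ is the union of its members. The total weight $w$ satisfies
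\[
1\le w\le\exp\Big(\sum_{b\in B}\lambda(\{b\})\Big)=O(1).
\]
From now on, let $\cS$ be a random collection, chosen independently of $Z$ with probability proportional to its weight. Removing a link from a collection divides its weight by $p^{k-1}$, so
\begin{equation}\label{eq:spread}
\PP(S\in\cS)\le p^{k-1}\quad\text{for every link $S$},\qquad\PP(x\in Q)=O(1/n)\quad\text{for every }x\in V.
\end{equation}
The second bound follows from the first because, by~\eqref{eq:deg}, each $x$ lies in $O(n^{k-3})$ links of vertices of $B$.

Call a colouring of $Q$ \emph{extendable} if $B$ can be coloured so that no edge inside $B$ is monochromatic, and no edge $S\cup\{b\}$ with $S\in\cS$ and $b\in B$ is monochromatic. Say that $\cS$ \emph{defeats} a set $Z_0$ if, for every proper colouring $\varphi$ of $Z_0$, there is no extendable colouring of $Q$ from the lists $L_\varphi$.

\begin{cl}\label{cl:defeat}
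There is a constant $\gamma>0$ such that, with probability at least $\gamma$, we have $Z\notin\cR$ and $\PP_\cS(\cS\text{ defeats }Z)\ge\gamma$.
\end{cl}

\begin{proof}
With probability at least $\delta/2$, the event in~\eqref{eq:booster} and the event used to define $M$ both occur. For such an outcome $Z_1$, put $\cS_1=\cS_{Z_1}(B)$, $Q_1=Q(\cS_1)$ and $Z_0=Z_1\setminus Q_1$. Clearly $Z_0\notin\cR$.

By Lemma~\ref{lem:local}, each edge inside $Z_1\cup B$ is of one of four kinds: it lies inside $Z_0$; it has one vertex in $Q_1$ and the others in $Z_0$; it has the form $S\cup\{b\}$ with $S\in\cS_1$ and $b\in B$; or it lies inside $B$. Since $Z_1\cup B\in\cR$, it follows that $\cS_1$ defeats $Z_0$.

The map $Z_1\mapsto(Z_0,\cS_1)$ is injective, and
\[
\PP(Z=Z_1)=\Big(\frac p{1-p}\Big)^{|Q_1|}\PP(Z=Z_0)\le2w\,\PP(Z=Z_0)\,\PP(\cS=\cS_1).
\]
Summing over $Z_1$ gives $\PP(Z\notin\cR\text{ and $\cS$ defeats }Z)\ge\delta/(4w)$. The claim follows with any constant $\gamma\le\delta/(8w)$.
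\end{proof}

Given a partial colouring $\psi$, let $X_j=\{x\in V\colon L_\psi(x)\subseteq\{j\}\}$ for each $j\in[r]$, and define obstructions with respect to these sets. Note that no proper colouring of a set containing an obstruction can extend $\psi$.

\begin{cl}\label{cl:dense}
There are constants $\theta,t>0$ with the following property. Let $\psi$ be a partial colouring such that, with probability at least $\gamma/2$, there is no extendable colouring of $Q$ from the lists $L_\psi$. Then there is a $\theta$-dense family of copies of a tree with at most $t$ edges, all of which are obstructions.
\end{cl}

\begin{proof}
Let $\beta>0$ be a small constant. A vertex with an empty list lies in every $X_j$, so it is an obstruction on its own. We may therefore assume that there are at most $\beta n$ such vertices.

By~\eqref{eq:spread}, each of the following events has probability $O(\beta)$:
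\begin{itemize}
\item some vertex of $Q$ has an empty list;
\item for some $b\in B$ and $j\in K_\beta(b)$, a member of $\cS$ is a link of $b$ contained in $X_j$.
\end{itemize}
So if $\beta$ is small enough, there is a collection $\cS$ for which neither event occurs, and for which $Q$ has no extendable colouring from the lists $L_\psi$.

Colour $Q$ from these lists so that a member of $\cS$ is monochromatic in colour $j$ only if it is contained in $X_j$. This is possible because the members are disjoint and have at least two elements each. A proper colouring of $B$ from the lists $K_\beta$ would show that this colouring of $Q$ is extendable. Hence $B$ has no such colouring, and the claim follows from $(ii)$.
\end{proof}

Now fix $\eps>0$ in the range of~\eqref{eq:slow} with $K\eps<\gamma/4$. Let $c>0$ be a constant for which Lemma~\ref{lem:trees} holds, with this $\eps$ and $\theta$, for all trees with at most $t$ edges. Finally, fix $\eta<\min\{c,\gamma/2\}$. By~\eqref{eq:spread}, we may apply Proposition~\ref{prop:frozen} with $X=Q$.

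With probability at least $\gamma/2$, the set $Z$ satisfies the conclusions of both Claim~\ref{cl:defeat} and Proposition~\ref{prop:frozen}. Fix such a set, and let $\psi\in\Psi$. With probability at least $\gamma-\eta\ge\gamma/2$, the collection $\cS$ defeats $Z$ and some proper colouring $\varphi$ of $Z$ has $L_\varphi\supseteq L_\psi$ on $Q$. In that case $Q$ has no extendable colouring from the lists $L_\psi$. So Claim~\ref{cl:dense} applies to every $\psi\in\Psi$.

Let $Z'$ be an independent copy of $V_{\eps p}$. By Lemma~\ref{lem:trees} and the union bound, with probability at least $1-e^{(\eta-c)N}=1-o(1)$, the set $Z'$ contains an obstruction for every $\psi\in\Psi$. When this happens, $Z\cup Z'\in\cR$. Hence
\[
\mu\big((1+\eps)p\big)-\mu(p)\ge\PP\big(Z\notin\cR\text{ and }Z\cup Z'\in\cR\big)\ge\gamma/2-o(1),
\]
which contradicts~\eqref{eq:slow}.
\end{proof}

\section{Equations in three variables}\label{sec:three}

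In this section we prove Theorem~\ref{thm:groups} and the case $k=3$ of Theorem~\ref{thm:rado}. We apply Proposition~\ref{prop:criterion} with $\cB$ the family of sets that have a proper $2$-colouring.

To check $(i)$, suppose that with probability at least $\delta$ the set $V_p$ has a subset of size at most $L$ that is not in $\cB$. Then so does $V_{\rho p}$, with probability at least $\delta\rho^L$. For a small constant $\rho>0$, this contradicts Theorem~\ref{thm:weak}.

To check $(ii)$, let $B\in\cB$ have no proper colouring from the lists $K_\beta$. Then at most one colour belongs to $K_\beta(b)$ for all $b\in B$. After relabelling, for each $j\in[r-1]$ some vertex has at least $\beta n$ links in $X_j$. By~\eqref{eq:deg},
\begin{equation}\label{eq:densesets}
|X_j|=\Omega(n)\qquad\text{for every }j\in[r-1].
\end{equation}

Let $T$ be the tree that consists of a central edge and $r-1$ further edges at each of its three vertices. Consider a copy of $T$ with central edge $\{x_1,x_2,x_3\}$ in which, for each $i\in[3]$ and $j\in[r-1]$, the $j$th link at $x_i$ lies in $X_j$. Such a copy is an obstruction, since $x_1$, $x_2$ and $x_3$ would all have to receive colour $r$. So it suffices to find $\Omega(n^{2+3(r-1)})$ copies of this kind.

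\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $\Sigma=\{w\in G^3\colon w_1+w_2=w_3\}$. Choose $\sigma_{ij}\in G$ independently and uniformly for $i\in[3]$ and $j\in[r-1]$, and let
\[
D=\big\{w\in\Sigma\colon w_i+\sigma_{ij}\in X_j\text{ for all }i,j\big\}.
\]
By~\eqref{eq:densesets}, $\Ex|D|=\Omega(n^2)$, and so $\Ex|D|^2=\Omega(n^4)$. Thus there are $\Omega(n^{4+3(r-1)})$ choices of $(\sigma,w,w')$ with $w,w'\in D$.

For each such choice, put $x=w-w'\in\Sigma$ and $u_{ij}=w'_i+\sigma_{ij}$. Then both $u_{ij}$ and $u_{ij}+x_i$ lie in $X_j$. Each pair $(x,u)$ arises from at most $n^2$ choices, so we obtain $\Omega(n^{2+3(r-1)})$ such pairs.

A coincidence between two of the elements $x_i$, $u_{ij}$, $u_{ij}+x_i$ determines one of the parameters $x_1,x_2,u_{ij}$ in terms of the others. So only $O(n^{1+3(r-1)})$ pairs have a coincidence, and the rest give the required copies of $T$.
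\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rado} for $k=3$]
Suppose first that $a_1+a_2+a_3=0$. By Roth's theorem in its supersaturated form (see~\cite{FGR}), every subset of $[n]$ of size $\Omega(n)$ contains $\Omega(n^2)$ solutions with distinct entries. So $X_1$ contains $\Omega(n^2)$ edges, and each of them is an obstruction.

Otherwise two of the coefficients cancel, and the equation can be written as $a(x_1-x_2)=a'x_3$ with $a,a'>0$. Fix two linearly independent solutions $f,g$ in positive integers, and let
\[
\Sigma=\big\{sf+s'g\colon s,s'\in[\ell]\big\},
\]
where $\ell=\Theta(n)$ is chosen so that all entries of these vectors are at most $n/(aa')$. Choose $\sigma_{ij}\in\{-n,\dots,n\}$ independently and uniformly, and let
\[
D=\big\{w\in\Sigma\colon a'w_i+\sigma_{ij}\in X_j\text{ for all }i,j\big\}.
\]
Again $\Ex|D|=\Omega(n^2)$. Regard $D$ as a subset of $[\ell]^2$. Two applications of the Cauchy--Schwarz inequality show that it contains the corners of at least $|D|^4/(4\ell^4)-\ell^3$ non-degenerate axis-parallel rectangles. By convexity, the expected number of rectangles is $\Omega(n^4)$.

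Let $w$ and $w'$ be the upper right and lower left corners of such a rectangle. Then $x=a(w-w')$ solves the equation in $[n]$. Moreover, with $u_{ij}=a'w'_i+\sigma_{ij}$, both $u_{ij}$ and $u_{ij}+a'x_i/a$ lie in $X_j$, and together with $x_i$ they form a solution. As in the previous proof, we obtain $\Omega(n^{2+3(r-1)})$ pairs $(x,u)$, and only $O(n^{1+3(r-1)})$ of them fail to give a copy of $T$.
\end{proof}

\section{Equations in four or more variables}\label{sec:four}

Throughout this section, $k\ge4$ and $V=[n]$. The example in the Introduction shows that~\eqref{eq:densesets} need not produce any obstruction in this case, so we must use the structure of $B$. We first show that the failure of list colouring on a typical bounded set is always witnessed by a tree. We then show that a single witness yields a dense family.

\subsection{Typical bounded sets}

An \emph{exploration} is a sequence of edges $e_1,\dots,e_t$ in which each $e_i$ with $i\ge2$ meets the union of the earlier edges in $j_i$ vertices, where $1\le j_i\le k-1$. The other vertices of $e_i$ are \emph{new}. The \emph{excess} of the exploration is $\sum_{i\ge2}(j_i-1)$.

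Let $\cB$ be the family of sets that contain no exploration of excess at least $2$. By~\eqref{eq:lambda}, the expected number of explorations in $V_p$ of bounded length and excess $s$ is $O(N^{1-s})$. So $\cB$ satisfies condition $(i)$ of Proposition~\ref{prop:criterion}.

Given non-empty lists on the vertices of a set $B$, call a vertex \emph{free} if its list has at least two colours. Call the lists \emph{stable} if no colouring from the lists makes monochromatic an edge that has at most one free vertex.

\begin{lemma}\label{lem:stable}
Every $B\in\cB$ has a proper colouring from any stable lists.
\end{lemma}

\begin{proof}
Suppose not, and let $\cK$ be a minimal set of edges inside $B$ that cannot be properly coloured from the lists. Then $\cK$ is connected. For each $e\in\cK$, there is a colouring in which $e$ is the only monochromatic edge of $\cK$. By stability, $e$ has at least two free vertices. Recolouring a free vertex $v\in e$ must create a monochromatic edge of another colour, so
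\begin{equation}\label{eq:second}
\text{for each free $v\in e$ there is $f\in\cK$ with $f\cap e=\{v\}$.}
\end{equation}

\begin{cl}\label{cl:nofree}
No exploration in $\cK$ of excess $1$ ends with an edge that has a new free vertex.
\end{cl}

\begin{proof}
Take a longest such exploration. Let $e$ be its last edge, let $W$ be the union of the earlier edges, and let $v\in e\setminus W$ be free. Let $f$ be given by~\eqref{eq:second}.

If $f\subseteq W\cup\{v\}$, then $f$ meets $W$ in $k-1\ge3$ vertices, and replacing $e$ by $f$ gives an exploration of excess at least $2$. So $f$ has a vertex outside $W\cup e$, and can be appended to the exploration. Since the excess cannot increase, $f$ has only one old vertex. Hence it has a new free vertex, which contradicts maximality.
\end{proof}

Every edge of $\cK$ has two vertices that lie in other edges of $\cK$, so $\cK$ contains a Berge cycle. Let $C=(e_1,\dots,e_t)$ be a shortest one. If $t=2$, then its edges share exactly two vertices, because $B\in\cB$. If $t\ge3$, then consecutive edges share exactly one vertex and other pairs of edges are disjoint. In either case, call the $t$ shared vertices the \emph{junctions}.

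We can explore $C$ with excess $1$ and with any prescribed edge last. By Claim~\ref{cl:nofree}, every free vertex of $C$ is a junction. Next, if an edge of $\cK$ had vertices both inside and outside $C$, we could append it to an exploration of $C$. It would have only one old vertex, and hence a new free vertex, contrary to Claim~\ref{cl:nofree}. Since $\cK$ is connected, it follows that all its vertices lie in $C$, and so each of its edges contains two junctions.

If $t=2$, this contradicts~\eqref{eq:second}. If $t\ge3$, an edge of $\cK$ not in $C$ would lie on a cycle of length at most $t/2+1<t$. So $\cK=C$, and all junctions are free. For each $i$, give the junction in $e_i\cap e_{i+1}$ a colour different from that of some non-junction vertex of $e_i$, where $e_{t+1}=e_1$. This colouring is proper, a contradiction.
\end{proof}

\begin{lemma}\label{lem:unfold}
Let $B\in\cB$ with $|B|\le L$, and suppose that $B$ has no proper colouring from lists $K(b)\subseteq[r]$. Then there are a tree $T$, of size bounded in terms of $L$, $k$ and $r$, and a homomorphism $h\colon T\to\cH$ with image in $B$, such that $T$ has no proper colouring from the lists $K(h(v))$.
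\end{lemma}

\begin{proof}
We use unit propagation. Whenever all vertices of an edge $e\subseteq B$ other than $b$ have the list $\{j\}$, delete $j$ from the list of $b$. Stop when some list is empty or no deletion is possible. There are at most $rL$ steps. If no list is empty at the end, then the final lists are stable, and Lemma~\ref{lem:stable} gives a proper colouring of $B$. So some list becomes empty.

We claim that whenever $j$ is missing from the current list of $b$, there is a rooted tree of bounded size, with a homomorphism $h$ into $B$ that sends the root to $b$, such that no proper colouring from the lists $K\circ h$ gives the root colour $j$. If $j\notin K(b)$, a single vertex will do. If $j$ was deleted because of an edge $e$, start with a copy of $e$ rooted at $b$. At each of its other vertices $b'$, attach the trees already found for the pairs $(b',j')$ with $j'\ne j$. These force $b'$ to take colour $j$, which proves the claim by induction.

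Finally, take a vertex whose list is empty, and glue its $r$ trees together at the root.
\end{proof}

\subsection{Perturbing a tree}

The image of $h$ may consist of very special integers. We move it to many typical positions, using the standard fact that a convolution of three or more dense sets is almost invariant under translation by a Bohr set.

\begin{lemma}\label{lem:perturb}
For every tree $T$ and every $\beta>0$, there exists $\theta>0$ such that the following holds for large $n$. Given $X_1,\dots,X_r\subseteq[n]$ and a homomorphism $h\colon T\to\cH$, there is a $\theta$-dense family of copies $y$ of $T$ such that
\[
K_\theta(y(v))\subseteq K_\beta(h(v))\qquad\text{for every vertex $v$ of $T$.}
\]
\end{lemma}

\begin{proof}
Let $A=\sum_i|a_i|$, choose a prime $P$ with $An<P\le2An$, and set $\tau=\beta/\big(10k(2A)^{k-2}\big)$. Write $e_P(x)=e^{2\pi\mathrm{i}x/P}$ and $\widehat X_j(\xi)=P^{-1}\sum_{x\in X_j}e_P(\xi x)$.

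For $y\in[n]$, let $P^{k-2}g_{ij}(y)$ be the number of solutions of~\eqref{eq:main} with $x_i=y$ and all other entries in $X_j$, where we now allow repeated entries. On $[n]$ the equation is equivalent to its reduction modulo $P$, so
\[
g_{ij}(y)=\sum_{\xi\in\ZZ_P}e_P(a_i\xi y)\prod_{l\ne i}\widehat X_j(a_l\xi).
\]
Let $\Gamma$ be the set of $\xi$ such that $|\widehat X_j(a_l\xi)|\ge\tau$ for some $j$ and $l$. By Parseval's identity, $|\Gamma|\le rk\tau^{-2}$. Each product above has at least three factors. By the Cauchy--Schwarz inequality and Parseval's identity, the absolute values of the products sum to at most $1$ over all $\xi$, and to at most $\tau$ over $\xi\notin\Gamma$.

Call an integer $u$ \emph{small} if $a_i\xi u/P$ is within $\tau$ of an integer for all $i\in[k]$ and $\xi\in\Gamma$. If $u$ is small and $y,y+u\in[n]$, then
\[
|g_{ij}(y+u)-g_{ij}(y)|\le2\pi\tau+2\tau\le9\tau.
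\]
Now suppose that $j\notin K_\beta(y)$. Then $g_{ij}(y)\ge10\tau$ for some $i$, and hence $g_{ij}(y+u)\ge\tau$. Only $O(n^{k-3})$ of the solutions counted by $g_{ij}(y+u)$ have a repeated entry, so $y+u$ has at least $\tau n^{k-2}/k!$ links in $X_j$. We have shown that, for $\theta\le\tau/k!$,
\begin{equation}\label{eq:bohr}
K_\theta(y+u)\subseteq K_\beta(y)\qquad\text{whenever $u$ is small and }y,y+u\in[n].
\end{equation}

Order each edge of $T$ so that its image under $h$ solves~\eqref{eq:main}; there are only boundedly many possible orderings. This defines a linear system with one variable for each vertex of $T$, and $h$ is one of its solutions. If $T$ has $t$ edges, then the real solutions form a space $U$ of dimension $d=1+(k-2)t$, and the integer solutions form a lattice $\Lambda$ of rank $d$. We need two properties of $U$.

First, $U$ contains a vector with all entries positive. Indeed, the coefficients of~\eqref{eq:main} have both signs, so any positive value of one variable extends to a positive solution, and we can proceed edge by edge. After scaling, we find a ball $\mathbb B$ in $U$, independent of $n$, all of whose points have entries in $(0,1)$.

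Second, no two entries are identically equal on $U$. Given vertices $v\ne v'$, let $e$ be the last edge on the path from $v$ to $v'$. We can vary the entry at $v'$ without changing the entry at $v$, by compensating at a vertex of $e$ that is not on the path, and then extending outwards. Hence only $O(n^{d-1})$ solutions with entries in $[n]$ have two equal entries.

Let $J=\lceil1/\tau\rceil^{k|\Gamma||V(T)|}$, which is bounded. There are $\Omega(n^d)$ vectors $w\in\Lambda$ with $h+Jw\in n\mathbb B$. For each of them, Dirichlet's theorem on simultaneous approximation gives $s\in[J]$ such that all entries of $sw$ are small. The vector $y=h+sw$ lies on the segment joining $h$ to a point of $n\mathbb B$, so its entries are in $[n]$. By~\eqref{eq:bohr}, it satisfies the required inclusions.

Each $y$ arises from at most $J$ vectors $w$. After discarding those with two equal entries, we are left with $\Omega(n^d)$ copies of $T$. The lemma follows on taking $\theta$ small enough.
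\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rado} for $k\ge4$]
It remains to check condition $(ii)$ of Proposition~\ref{prop:criterion}. Let $B\in\cB$ with $|B|\le L$ have no proper colouring from the lists $K_\beta$. Take $T$ and $h$ from Lemma~\ref{lem:unfold}, and then a $\theta$-dense family of copies $y$ of $T$ from Lemma~\ref{lem:perturb}.

Form a tree $T^+$ by attaching to each vertex $v$ of $T$ one new edge for each colour $j\notin K_\beta(h(v))$. Extend each copy $y$ to $T^+$ by choosing, for every such pair $(v,j)$, a link of $y(v)$ that lies in $X_j$ and avoids all previously chosen vertices. By~\eqref{eq:deg}, there are at least $\theta n^{k-2}-O(n^{k-3})$ choices each time. So the resulting family of copies of $T^+$ is $\theta'$-dense for some constant $\theta'>0$.

Suppose that one of these copies has a proper colouring in which the vertices in $X_j$ receive colour $j$ for every $j$. Then each $y(v)$ receives a colour from $K_\beta(h(v))$, contradicting the choice of $T$. Hence all the copies are obstructions. There are only boundedly many possibilities for $T^+$, so the constants depend only on $L$ and $\beta$, as required.
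\end{proof}

\end{document}
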